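\documentclass{amsart}
\usepackage{amssymb, amsthm, mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\isomto}{\overset{\sim}{\to}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Affine}{\mathbb{A}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\FRP}{\mathrm{FRP}}
\newcommand{\RPS}{\mathrm{RPS}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sheafhom}{\mathscr{H}\mkern-5mu\mathit{om}}

\title[Duality for $p$-primary nearby cycles]{Duality for $p$-primary nearby cycles with constructible coefficients}
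\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove finiteness and duality for the $p$-primary nearby cycles of arbitrary constructible sheaves, viewed on the flat relatively perfect site of the special fiber. The results hold for all schemes of finite type over a henselian discrete valuation ring of mixed characteristic $(0,p)$ whose residue field has finite $p$-rank, which solves a problem of Kato and Suzuki. They also hold for all $p$-adically complete noetherian rings that are $F$-finite modulo $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kato's duality for $p$-primary \'etale sheaves on a variety $Y$ of characteristic $p$ (\cite{Kat86} in the smooth case, \cite{Kat87} in general) takes place on the site $Y_{\FRP}$. Its objects are the flat $Y$-schemes with invertible relative Frobenius, and its coverings are the \'etale ones. Put $\Lambda_n=\Z/p^n\Z$. The complexes of $\Lambda_n$-modules to which the duality applies form the triangulated category $D_0(Y)$ generated by coherent sheaves.

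Kato and Suzuki \cite{KS19} carried the smooth theory over to mixed characteristic. Let $\Order_K$ be a henselian discrete valuation ring of characteristic $(0,p)$ with residue field $k$, where $[k:k^p]=p^{r_0}<\infty$. Let $X$ be smooth over $\Order_K$ of relative dimension $d$, and put $r=r_0+d$. They showed that the nearby cycles $R\Psi\Lambda_n(s)[s]$ and $R\Psi\Lambda_n(t)[t]$, for $s+t=r+1$, are in perfect duality with values in $\nu_n(r)=W_n\Omega^r_{\log}$. This holds on the smaller site $Y_{\RPS}$ of relatively perfectly smooth schemes over the special fiber. They asked for an extension to non-smooth $X$ and to constructible coefficients.

In this paper we give that extension, and we also dispense with the base $\Order_K$. Let $X$ be a noetherian scheme, and put $U=X[1/p]$ and $Y=X\otimes\F_p$. Assume that $Y$ is $F$-finite, that is, its Frobenius is finite. For a complex $F$ on $U$, the complex $R\Psi F$ on $Y_{\FRP}$ sends an algebra $R$ to $R\Gamma(\tilde R[1/p],F)$, where $\tilde R$ is the canonical lifting of $R$ over $X$. In order to have a dualizing complex $\K_U$ on $U$, we consider the following condition.
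\begin{itemize}
\item[$(*)$] $X$ is excellent of finite dimension, $Y$ is $F$-finite, and $X$ is equipped with a dimension function $\delta$ such that $[\kappa(y):\kappa(y)^p]=p^{\delta(y)}$ for $y\in Y$.
\end{itemize}
Every scheme of finite type over $\Order_K$ satisfies $(*)$. So does every scheme of finite type over a $p$-adically complete noetherian ring that is $F$-finite modulo $p$. On $Y_{\FRP}$ there is a dualizing complex $\K_Y$, which is $\nu_n(r)[r]$ in the smooth case. Write $D_U$ and $D_Y$ for the associated duality functors. Our main result, restated as Theorem \ref{thm: main}, is the following.

\begin{Thm}\label{thm: intro}
Let $X$ be a noetherian scheme with $Y$ $F$-finite, and let $F\in D^b_c(U,\Lambda_n)$. Then $R\Psi F$ belongs to $D_0(Y)$. If $X$ satisfies $(*)$, then there is a canonical morphism $R\Psi\K_U\to\K_Y[1]$, and it induces an isomorphism
\[
R\Psi(D_UF)\isomto D_Y(R\Psi F)[1].
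\]
\end{Thm}

For example, let $X$ be of finite type over $\Order_K$ with $U$ smooth of pure dimension $d$. The special fiber may be semistable or arbitrarily singular. For a local system $L$ of free $\Lambda_n$-modules on $U$, with no restriction on its ramification, we obtain a perfect pairing
\[
R\Psi L\otimes^L R\Psi L^\vee(r+1)\to\K_Y[-2r-1].
\]
When $X$ is smooth and $L$ is a Tate twist, its restriction to $Y_{\RPS}$ is the pairing of \cite{KS19} up to a locally constant unit. The theorem also applies to quotients of $\Z_p\langle x_1,\dots,x_d\rangle$ and of $\Z_p[[x_1,\dots,x_d]]$, where neither the scheme nor the sheaf need be algebraizable. It is the $p$-primary counterpart of Deligne's finiteness theorem \cite{Del77} and of the duality of Gabber and Illusie \cite[Th\'eor\`eme 4.2]{Ill94}.

The closest later work that we know of concerns $X=\Spec\Order_K$. Bertapelle and Suzuki \cite{BS20} represented the sheaves $R^q\Psi\Lambda_n(s)$ by relatively perfect unipotent groups, and Galet \cite{Gal25} extended the duality to finite Galois modules. With Tate twists as coefficients, there are arithmetic dualities for semistable families by Sato \cite{Sat07} and for two-dimensional local rings by Suzuki \cite{Suz21}. Baudin and R\"ulling \cite{BR26} study the site $Y_{\FRP}$ and Kato's duality for $F$-finite $Y$ in connection with Cartier crystals.

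The proof takes the theorem of \cite{KS19} as input and computes no further graded pieces. Its starting point is that a sheaf on $Y_{\FRP}$ that commutes with filtered colimits and satisfies formal gluing behaves like a quasi-coherent sheaf (Proposition \ref{prop: qc}). Nearby cycles have both properties by the arc descent of Bhatt and Mathew \cite{BM21}. This makes two prime-to-$p$ methods available: Deligne's global-to-local argument \cite{Del77}, and Gabber's partial algebraization \cite[Expos\'es IV, V]{ILO14}. We need the latter along a subscheme rather than at a point, and prove it in that form in Section \ref{sec: devissage}. The complexes $R\Psi F$ are bounded by the theorem, but we do not determine their exact amplitude.

\section{The flat relatively perfect site}

In this section $Y$ is a noetherian $F$-finite $\F_p$-scheme. It is excellent of finite dimension \cite{Kun76}. If it is affine, its ring is a quotient of a regular ring with a finite $p$-basis \cite[Remark 13.6]{Gab04}. Over a regular base every relatively perfect scheme is flat \cite[Proposition 5.2]{Kat86}, so $Y_{\FRP}$ is then the site $Y_{\RP}$ of \cite{KS19}.

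Put $\Lambda=\Lambda_1$ and $D(Y)=D^+(Y_{\FRP},\Lambda_n)$. We regard $M\in D(Y)$ as the sheaf $R\mapsto M(R)=R\Gamma(\Spec R,M)$ on affine objects, with values in the derived $\infty$-category. A coherent sheaf $E$ gives the sheaf $R\mapsto E\otimes R$, and $\Order_Y$ gives $\Ga$. These sheaves generate $D_0(Y)$ as a triangulated category. Proper direct images preserve $D_0$ by flat base change.

Let $B$ be a noetherian ring, $I\ni p$ an ideal, and $R$ a flat relatively perfect $B/I$-algebra. Then $R$ lifts uniquely to a flat $B/I^m$-algebra for each $m$, and these liftings are formally \'etale \cite[Lemma 1]{Kat82}. Their limit $\tilde R$ is the \emph{canonical lifting}. It is flat over $B$, and $\tilde R\otimes_BN$ is complete for every finite $B$-module $N$ \cite[Tag 0912]{Sta}. If $B$ is $F$-finite of characteristic $p$, taking for $N$ the Frobenius pushforward of $B$ shows that $\tilde R$ is relatively perfect over $B$. In particular, nilpotent thickenings change neither the topos nor $D_0$.

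We call $M\in D(Y)$ \emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(F)] The functor $R\mapsto M(R)$ commutes with filtered colimits.
\item[(E)] If $Z\subset Y$ is a closed subscheme and $R\to R'$ is an isomorphism over $Z$, then $R\Gamma_Z(R,M)\isomto R\Gamma_Z(R',M)$.
\end{itemize}
These conditions are Zariski local on $Y$. They define a thick subcategory that contains $D_0(Y)$ and is stable under the functors $R\Gamma_Z$. Put $Y_y=\Spec\Order_{Y,y}$ and $\Supp M=\{y : M|_{Y_y}\ne0\}$. This set is stable under specialization. By (F), the stalks of an admissible $M$ are its values on strictly henselian rings. Hence $M$ vanishes on any open set disjoint from $\Supp M$.

\begin{Prop}\label{prop: closed}
Let $i\colon Z\to Y$ be a closed immersion. Then $i_*\colon D(Z)\to D(Y)$ is fully faithful, and it preserves and reflects admissibility. For admissible $M\in D(Y)$ there is an object $i^!M\in D(Z)$ with $i_*i^!M=R\Gamma_ZM$, and
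\[
i_*R\sheafhom(L,i^!M)\cong R\sheafhom(i_*L,M).
\]
\end{Prop}

\begin{proof}
We may assume that $Y$ is affine and $Z=V(I)$. Canonical lifting is right adjoint to $R\mapsto R/IR$. So $i^*M$ is the sheafification of $S\mapsto M(\tilde S)$. Thus $i^*$ is exact and $i^*i_*=\mathrm{id}$. The assertion on admissibility follows by applying reduction, or canonical lifting, to the diagrams in (F) and (E).

Let $N=R\Gamma_ZM$. By (E), we have $N(R)=N(\tilde S)$ for $S=R/IR$. Since \'etale coverings of $S$ lift to $\tilde S$, the presheaf $S\mapsto N(\tilde S)$ is a sheaf. Its direct image is $N$. The last formula follows from full faithfulness, since $i_*L$ vanishes outside $Z$.
\end{proof}

The proof shows that, for affine $Y$, the object $i^!M$ depends only on the restriction of $M$ to the completion of $Y$ along $Z$. Here and below, completions are taken as affine schemes.

\begin{Prop}\label{prop: qc}
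Let $M$ be admissible and $E$ coherent. For a point $y$ and a coherent ideal $J$, we have
\begin{gather*}
\varinjlim_{V\ni y}\Hom_{D(V)}(E,M)=\Hom_{D(Y_y)}(E,M),\\
\varinjlim_m\Hom_{D(Y)}(J^mE,M)=\Hom_{D(Y\setminus V(J))}(E,M).
\end{gather*}
\end{Prop}

\begin{proof}
Let $Q$ be the derived direct image of $R\sheafhom_{\Lambda_n}(\Ga,M)$ on the Zariski site of $Y$. It is a complex of $\Order_Y$-modules, and $R\Hom(E,M)=R\Hom_{\Order_Y}(E,Q)$ by adjunction and flatness. We claim that, for $Y=\Spec A$ and a multiplicative set $\Sigma\subset A$,
\begin{equation}\label{eq: localization}
\Sigma^{-1}\Ext^q_{D(A)}(\Ga,M)\isomto\Ext^q_{D(\Sigma^{-1}A)}(\Ga,M).
\end{equation}
Then $Q$ has quasi-coherent cohomology and its formation commutes with passage to $Y_y$. This gives the first formula, and the second becomes Deligne's formula \cite[Proposition 4]{Del66}.

Write $A$ as a quotient of a regular ring with a $p$-basis. By Proposition \ref{prop: closed} and a finite projective resolution of $A$, it suffices to prove \eqref{eq: localization} for that ring. Now $\Ga^m$ is represented by the relative perfection $R_m$ of a polynomial ring. Mac Lane's resolution \cite{Mac57} of a $\Lambda_n$-module $G$ is functorial. As $\Lambda_n$ is finite, its terms are functorial summands of finite sums of modules $\Lambda_n[G^m]$. So $\Ext^*(\Ga,M)$ is the abutment of a spectral sequence whose terms are summands of finite sums of groups $H^bM(R_m)$. By (F), we may therefore assume that $\Sigma$ is generated by one element $t$. Put $N=R\Gamma_{V(t)}M$. We must show that $\Ext^q(\Ga,N)[1/t]=0$.

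Let $R_{m,\infty}$ be the colimit of $R_m$ along the endomorphism induced by multiplication by $t$ on $\Ga^m$. For a flat relatively perfect $A/t$-algebra $S$, we have
\[
\Hom(R_{m,\infty}/t,S)=\Hom(R_{m,\infty},\tilde S)=\varprojlim\bigl(\cdots\xrightarrow{t}\tilde S^m\xrightarrow{t}\tilde S^m\bigr)=\{0\},
\]
because $\tilde S$ is $t$-adically separated. Hence $A/t\isomto R_{m,\infty}/t$. By (E) and (F),
\[
N(A)\isomto N(R_{m,\infty})=\varinjlim_t N(R_m).
\]
After the colimit along $t$, the morphism $\Ga\to0$ thus induces an isomorphism of the spectral sequences for $N$. The one for the zero sheaf converges to zero, as required.
\end{proof}

\begin{Prop}\label{prop: field}
Let $k$ be an $F$-finite field. Then $D_0(k)$ is closed under direct summands. For a finite extension $g\colon\Spec l\to\Spec k$, the functor $g_*$ is conservative, and $g_*M\in D_0(k)$ implies $M\in D_0(l)$.
\end{Prop}

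\begin{proof}
The relative perfections of smooth commutative unipotent groups form an abelian subcategory of the category of sheaves, closed under extensions (\cite[Propositions 8.7, 8.12]{BS20}, \cite[\S3]{Suz22}). It therefore contains the cohomology sheaves of any summand of an object of $D_0(k)$. Conversely, such a group is a successive extension of kernels of smooth surjections between vector groups \cite[\S B.1]{CGP15}. So the summand lies in $D_0(k)$.

If $l/k$ is separable, then $M$ is a summand of $g^*g_*M$. If $l\subset k^{1/p}$, consider the three base change functors on relatively perfect schemes for $k\subset l\subset k^{1/p}\subset l^{1/p}$. Any two consecutive ones compose to an equivalence, so all are equivalences. Thus $g_*$ is an equivalence taking $\Ga$ to $\Ga^{[l:k]}$. The general case follows from these two.
\end{proof}

We next build admissible complexes out of coherent sheaves, one point at a time, in the manner of the localization theorem of Thomason and Neeman. Let $i_y\colon\Spec\kappa(y)\to Y_y$ be the inclusion.

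\begin{Prop}\label{prop: point}
Let $M$ be admissible. Assume that $M|_{Y_y}$ is supported in $\{y\}$ and is a summand of an object of $D_0(Y_y)$. Then $M|_{Y_y}\in i_{y*}D_0(\kappa(y))$. Moreover, there is a morphism $N\to M$, invertible on $Y_y$, where $N$ is the direct image of an object of $D_0(Z)$ and $Z$ is the reduced closure of $y$.
\end{Prop}

\begin{proof}
First let $Y=Y_y$, with maximal ideal $\mathfrak m$. We claim that any morphism from $G\in D_0(Y)$ to an admissible $M$ supported in $\{y\}$ factors through $i_{y*}D_0(\kappa(y))$. We use induction on the number of shifted coherent sheaves of which $G$ is a successive extension. Take a triangle $E[a]\to G\to G''$ with $G''$ shorter. By Proposition \ref{prop: qc}, the morphism $E[a]\to M$ factors through some $T'=(E/\mathfrak m^jE)[a]$. Let $M''$ be the cone of $T'\to M$. Then $G\to M''$ factors through $G''$, and hence through some $T''\in i_{y*}D_0(\kappa(y))$. So $G\to M$ factors through the homotopy pullback $M\times_{M''}T''$, which is an extension of $T''$ by $T'$. This proves the claim. The first assertion now follows from Propositions \ref{prop: closed} and \ref{prop: field}.

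For general $Y$, write $M|_{Y_y}$ as a successive extension of shifts of $\kappa(y)$. By Proposition \ref{prop: qc}, the first step $\kappa(y)[a]\to M|_{Y_y}$ extends to a morphism $E[a]\to M$, where $E$ is a nonzero ideal of $\Order_Z$. Pass to the cone and repeat.
\end{proof}

\begin{Prop}\label{prop: approximation}
Let $M$ be admissible. Let $V_1,\dots,V_m$ be open subschemes of $Y$ or localizations of affine opens, such that $M|_{V_a}$ is a summand of an object of $D_0(V_a)$. Then there is a morphism $N\to M$ that is invertible on each $V_a$, where $N$ is a successive extension of shifts of coherent sheaves on integral closed subschemes contained in $\Supp M$.
\end{Prop}

\begin{proof}
Let $G\to M|_{V_a}$ be a split surjection with $G\in D_0(V_a)$. If it vanishes on $Y_y$, then it vanishes near $y$ by Proposition \ref{prop: qc}. So $\Supp M\cap V_a$ is closed in $V_a$. Let $T(M)$ be the closure in $Y$ of the union of these sets. A generic point $y$ of $T(M)$ lies in some $\Supp M\cap V_a$, and Proposition \ref{prop: point} applies at $y$. The resulting cone $M'$ satisfies our hypotheses, and $\Supp M'\subset\Supp M\setminus\{y\}$. Hence $T(M')\subsetneq T(M)$. We conclude by noetherian induction.
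\end{proof}

\begin{Cor}\label{cor: local}
Let $i\colon Z\to Y$ be a closed immersion.
\begin{enumerate}
\item $D_0(Y)$ is closed under summands, and membership in it is Zariski local.
\item An object $L\in D(Z)$ lies in $D_0(Z)$ if and only if $i_*L\in D_0(Y)$.
\item Let $Y$ be affine with completion $\hat Y$ along $Z$. If an admissible $M$ lies in $D_0$ (resp.\ is zero) on $Y\setminus Z$ and on $\hat Y$, then $M\in D_0(Y)$ (resp.\ $M=0$).
\end{enumerate}
\end{Cor}

\begin{proof}
Assertions (1) and (2) follow from Propositions \ref{prop: approximation} and \ref{prop: closed}. In (3), Proposition \ref{prop: approximation} lets us assume that $M$ vanishes outside $Z$. Then $M=i_*i^!M$, and $M|_{\hat Y}$ is the direct image of the same object $i^!M$. Apply (2) to $Z\to\hat Y$.
\end{proof}

\begin{Prop}\label{prop: quasifinite}
Let $f\colon Y'\to Y$ be proper and $M\in D(Y')$ admissible. Assume that each point of $\Supp M$ is closed in its fiber. If $Rf_*M=0$, then $M=0$. If $Rf_*M\in D_0(Y)$, then $M\in D_0(Y')$.
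\end{Prop}

\begin{proof}
The set $T=f(\Supp M)$ is stable under specialization, so it contains $\Supp Rf_*M$. Let $s\in T$ have no proper generization in $T$. Over $Y_s$, the support of $M$ consists of closed points $y$ of the closed fiber. Looking at stalks, we find that $M=\bigoplus_yR\Gamma_yM$ over $Y_s$. Write $R\Gamma_yM$ as the direct image of $M_y\in D(\kappa(y))$, and let $g_y\colon y\to s$ be the projection. Then
\[
(Rf_*M)|_{Y_s}=i_{s*}\bigoplus_yg_{y*}M_y.
\]
This is nonzero by Proposition \ref{prop: field}. Hence $T=\Supp Rf_*M$, which proves the first assertion.

If $Rf_*M\in D_0(Y)$, then $T$ is closed, and $\bigoplus g_{y*}M_y\in D_0(\kappa(s))$ by Proposition \ref{prop: point}. By Mac Lane's resolution, $\Hom$ from an object of $D_0(\kappa(s))$ commutes with uniformly bounded below direct sums. So only finitely many $M_y$ are nonzero. They lie in $D_0(\kappa(y))$ by Proposition \ref{prop: field}. Apply Proposition \ref{prop: point} at each of these points and pass to the cone. This removes $s$ from $T$, and noetherian induction finishes the proof.
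\end{proof}

\section{Formulation of the duality}

From now on $X$ is a noetherian scheme with $Y=X\otimes\F_p$ $F$-finite, and $U=X[1/p]$. For $F\in D^+(U_{\mathrm{et}},\Lambda_n)$ and an affine object $\Spec R$ of $Y_{\FRP}$ lying over an affine open $\Spec B$ of $X$, put
\[
R\Psi F(R)=R\Gamma(\tilde R[1/p],F).
\]
The $X$-scheme $\Spec\tilde R$ does not depend on $B$.

\begin{Prop}\label{prop: Psi}
This defines an admissible object $R\Psi F\in D(Y)$. The functor $R\Psi$ commutes with proper direct images. It commutes with restriction along flat morphisms that are relatively perfect modulo $p$, such as localizations and completions.
\end{Prop}

\begin{proof}
For a quasi-compact quasi-separated $B$-scheme $T$, let $H(T)=R\Gamma(T/p,i^*Rj_*F)$, where $i$ and $j$ are the inclusions of $T/p$ and $T[1/p]$. For $T=\Spec S$, this is the cohomology of $F$ on $S^h[1/p]$ by \cite[Theorem 1]{Gab94}, and also on $\hat S[1/p]$ by \cite[Corollary 1.18 (2)]{BM21}. Here the henselization and the completion are along $p$. So $H$ commutes with filtered colimits of rings. It is an arc-sheaf \cite[Corollary 6.17]{BM21}. Hence it satisfies formal gluing \cite[Theorem 1.15]{BM21}: its sections with support in $V(\mathfrak a)$, for $\mathfrak a$ finitely generated, are unchanged by a ring map that is invertible modulo all powers of $\mathfrak a$. As $R\Psi F(R)=H(\tilde R)$, we obtain \'etale descent, (F) and (E).

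Let $f\colon X'\to X$ be proper and $F$ a complex on $X'[1/p]$. Then $Rf_*R\Psi F(R)=H(X'_{\tilde R})$. This equals $R\Gamma(X'_{\tilde R}[1/p],F)$ by proper base change for the henselian pair $(\tilde R,p)$ \cite{Gab94}. That in turn equals $R\Psi Rf_*F(R)$ by the usual proper base change. In the last assertion, the canonical liftings on the two sides coincide.
\end{proof}

Cup product gives morphisms $R\Psi F\otimes^LR\Psi G\to R\Psi(F\otimes^LG)$. For $X$ smooth over $\Order_K$, the restriction of $R\Psi F$ to $Y_{\RPS}$ is the complex of \cite[\S3]{KS19}. We will use that, for smooth $Y$, this restriction preserves $R\sheafhom(G,M)$ whenever $G\in D_0(Y)$ \cite[Proposition 2.2]{KS19}. In particular, it is fully faithful on $D_0(Y)$.

Call a noetherian ring $P$ \emph{standard} if it is $p$-complete and $p$-torsion-free and $\bar P=P/p$ is regular with a finite $p$-basis. The size $r$ of a $p$-basis is its \emph{rank}. For any lifting $x_1,\dots,x_r$ of a $p$-basis, $P$ is the canonical lifting of $\bar P$ over $\Z_p[x]$. Let $B$ be a $p$-complete noetherian ring with $B/p$ $F$-finite; we allow $pB=0$. A \emph{chart} of $B$ is a surjection $e\colon P\to B$ with $P$ standard. We also write $e$ for the associated closed immersions. Completing $P$ along the kernel of $P\to B/p$ gives another chart, which we call \emph{complete}.

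\begin{Prop}\label{prop: charts}
Charts exist. Given complete charts $P,P'$ of $B$, there is an isomorphism $P[[z_1,\dots,z_b]]\cong P'[[z'_1,\dots,z'_a]]$ compatible with the maps to $B$ that kill the new variables.
\end{Prop}

\begin{proof}
Take a surjection $\bar P\to B/p$ from a regular ring with $p$-basis $x$. Lift the images of $x$ to $B$. By formal \'etaleness, the surjection lifts to the canonical lifting $P$ of $\bar P$ over $\Z_p[x]$.

Let $x$ and $x'$ be lifted $p$-bases of $P$ and $P'$. Choose $g_j\in P$ with the same image in $B$ as $x'_j$. Then $(x,g+z)$ is a lifted $p$-basis of $P[[z]]$. Symmetrically, we get a lifted $p$-basis $(g'+z',x')$ of $P'[[z']]$ with the same image in $B$. Modulo powers of $p$, the two rings are formally \'etale over the same polynomial ring. Both are complete along the kernel of the map to $B/p$. Hence their maps to $B/p$ lift uniquely to mutually inverse isomorphisms. Compatibility with the maps to $B$ also follows from uniqueness of liftings.
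\end{proof}

Let $Y$ be regular with $\Omega^1_Y$ of rank $r$. Locally it is an object of the relatively perfect site of $\Affine^r_{\F_p}$, so the following results of \cite[Theorem 3.2 (ii), (4.2.4), Theorem 4.3]{Kat86} apply. The sequence $0\to\nu_1(r)\to\Omega^r\xrightarrow{C-1}\Omega^r\to0$ induces, for $E$ locally free, an isomorphism
\begin{equation}\label{eq: Kato}
\sheafhom_{\Order_Y}(E,\Omega_Y^r)\isomto R\sheafhom_\Lambda(E,\nu_1(r))[1].
\end{equation}
For complexes of $\Lambda$-modules in $D_0$, we have
\begin{equation}\label{eq: change n}
R\sheafhom_\Lambda(M,\nu_1(r))\isomto R\sheafhom_{\Lambda_n}(M,\nu_n(r)).
\end{equation}
Finally, $\nu_n(r)$ is \emph{dualizing}: the functor $R\sheafhom(\,\cdot\,,\nu_n(r))$ preserves $D_0(Y)$ and satisfies biduality on it.

\begin{Prop}\label{prop: Gysin}
Let $i\colon Z\to Y$ be a closed immersion of regular $F$-finite schemes of ranks $r$ and $r+c$. Cup product with the cycle class of $Z$ factors as
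\[
\nu_n(r)_Y\twoheadrightarrow i_*\nu_n(r)_Z\isomto R\Gamma_Z\nu_n(r+c)_Y[c].
\]
The resulting isomorphisms $\gamma_i\colon\nu_n(r)[r]\isomto i^!\nu_n(r+c)[r+c]$ are transitive and compatible with relatively perfect base change.
\end{Prop}

The cycle class (\cite{Gro85}, \cite{Shi07}) is locally the product of the first Chern classes with supports of equations of $Z$. Signs are those of the graded ring $\bigoplus\nu_n(q)[-q]$, in which these classes have even degree.

\begin{proof}
Locally $Y$ has a $p$-basis $x_1,\dots,x_r,t_1,\dots,t_c$ with $Z=V(t)$. So we may assume that $Z$ and $Y$ are affine spaces over $\F_p$. For $n=1$, the target is the fiber of $C-1$ on $\mathcal H^c_Z(\Omega^{r+c})$. This sheaf contains $i_*\Omega_Z^r$, compatibly with $C$, as the forms $\dlog t_1\wedge\dots\wedge\dlog t_c\wedge\omega$. On the quotient, $C$ is locally nilpotent because it lowers pole orders. This proves the case $n=1$.

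For any $n$, the target is therefore a sheaf in $D_0(Y)$. The factorization exists on smooth $Y$-schemes by the projection formula for the Gysin map of \cite[Chapitre II]{Gro85}. It exists on $Y_{\RPS}$ by passage to the limit, and then on $Y_{\RP}$ by full faithfulness. It is an isomorphism by induction on $n$. The last assertions follow from the corresponding properties of cycle classes and the surjectivity of the first arrow.
\end{proof}

We now construct $\K_Y$. For varieties, a dualizing complex is given in \cite{Kat87}; we do not use that construction. We borrow the use of pinnings from \cite[Expos\'e XVII]{ILO14}. For the analogous use of Gabber's presentations in coherent duality, see \cite{BBST26}.

For $y\in Y$, define $\delta(y)$ by $[\kappa(y):\kappa(y)^p]=p^{\delta(y)}$. A \emph{pinning} of an admissible $M$ is a family of isomorphisms $\nu_n(\delta(y))[\delta(y)]\isomto i_y^!(M|_{Y_y})$. Let $e$ be a chart of rank $r$ of an affine open of $Y$. Then $e^!\nu_n(r)[r]$ is pinned by the isomorphisms $\gamma$ for the closed points of the local rings of $\bar P$.

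\begin{Prop}\label{prop: KY}
There is a pinned complex $\K_Y$, unique up to unique isomorphism, that restricts to the pinned complex $e^!\nu_n(r)[r]$ for each chart $e$ of each affine open. It is dualizing for $D_0(Y)$.
\end{Prop}

\begin{proof}
Each $\K=e^!\nu_n(r)[r]$ is dualizing, by the regular case, Proposition \ref{prop: closed} and Corollary \ref{cor: local} (2). We have $\Lambda_n\in D_0$ by the Artin--Schreier sequence. So $\K\in D_0$ and $R\sheafhom(\K,\K)=\Lambda_n$. Thus $\K$ has no negative self-extensions and no nontrivial pinned automorphisms.

Completing a chart does not change the pinned complex $\K$. Neither does replacing $P$ by $P[[z]]$, by the transitivity of $\gamma$. By Proposition \ref{prop: charts}, any two charts therefore give isomorphic pinned complexes. The isomorphisms are unique, so they satisfy the cocycle condition. The complexes glue by \cite[3.2.2, 3.2.4]{BBD82}. The result is dualizing by Corollary \ref{cor: local} (1).
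\end{proof}

Condition $(*)$ passes to schemes of finite type, to localizations, and to completions along closed subsets of $Y$. It holds for $\Spec B$ when $B$ is $p$-complete and $F$-finite modulo $p$. Indeed, a standard ring of rank $r$ is excellent \cite{KuS21}, and we can take $\delta=r+1-\mathrm{codim}$. This is the only choice, since every point specializes into $Y$.

Under $(*)$, let $\K_U$ be Gabber's dualizing complex for $\delta|_U$ \cite[Expos\'e XVII, Th\'eor\`eme 0.2 and \S4]{ILO14}. The functor $D_U=R\sheafhom(\,\cdot\,,\K_U)$ is an involution of $D^b_c(U,\Lambda_n)$. If $U$ is regular with $\delta=a$ at its generic points, then $\K_U=\Lambda_n(a)[2a]$. The complexes $\K_U$ are canonically compatible with $Rf^!$. Both $\K_U$ and $D_U$ commute with regular base change, in particular with localization and completion. Put $D_Y=R\sheafhom(\,\cdot\,,\K_Y)$.

\begin{Thm}\label{thm: main}
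Let $X$ be a noetherian scheme with $Y$ $F$-finite, and let $F\in D^b_c(U,\Lambda_n)$.
\begin{enumerate}
\item $R\Psi F\in D_0(Y)$.
\item Under $(*)$, there is a canonical morphism $\Tr_X\colon R\Psi\K_U\to\K_Y[1]$.
\item Under $(*)$, the morphism $\theta_F\colon R\Psi D_UF\to D_Y(R\Psi F)[1]$ given by cup product and $\Tr_X$ is an isomorphism.
\end{enumerate}
\end{Thm}

\section{Algebraization along a closed subscheme}\label{sec: devissage}

Both (1) and (3) will follow from one d\'evissage. In this section all schemes $X$ satisfy $(*)$, and $F$ ranges over $D^b_c(U,\Lambda)$. For a ring $B$, let $B(x)$ be the localization of $B[x]$ at the monic polynomials.

\begin{Prop}\label{prop: devissage}
Suppose that certain pairs $(X,F)$ are called good, and that the following hold.
\begin{enumerate}
\item[(a)] For each $X$, the good $F$ form a thick subcategory. Goodness is Zariski local on $X$ and holds if $Y$ is empty. It is preserved by localization and by completion along closed subsets of $Y$.
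\item[(b)] Let $X$ be affine and $Z\subset Y$ closed. If $F$ is good on $X\setminus Z$ and on the completion along $Z$, then $F$ is good.
\item[(c)] For a finite morphism $g$, the complex $F$ is good if and only if $g_*F$ is.
\item[(d)] Let $B$ be $p$-complete and $f\colon\Proj^1_B\to\Spec B$ the projection. If $Rf_*F$ is good and $F$ is good on $\Spec B(x)$, then $F$ is good on $\Proj^1_B$.
\item[(e)] Let $W$ be the ring of Witt vectors of a perfect field, and $\Order$ a finite totally ramified extension of $W$. Let $P$ be a standard $W$-algebra such that $\bar P$ has a $p$-basis of units. Then $\Lambda$ is good on $\Spec(P\otimes_W\Order)$.
\end{enumerate}
Then all pairs are good.
\end{Prop}

\begin{proof}
We use induction on $\dim Y$. Let $\dim Y\le d$, and assume the result for special fibers of dimension less than $d$.

Let $y\in Y$ have reduced closure $Z$. By a \emph{formal neighborhood} of $y$ we mean the completion along $Z\cap V$ of an affine open $V\ni y$ of $X$. Say that $F$ is \emph{good along $y$} if it is good on some formal neighborhood. By (a), it is then good on all smaller ones, and such $F$ form a thick subcategory.

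It suffices to show that $F$ is good along every $y$. Indeed, suppose that the largest open set on which $F$ is good is not $X$. Applying (b) near a generic point of its complement gives a contradiction.

In proving goodness along $y$, we may replace $X$ by a formal neighborhood of $y$ at any time. Also, for $g$ finite, (c) shows that $g_*F$ is good along $y$ if and only if $F$ is good along all points over $y$.

\emph{Step 1: reduction to $F=\Lambda$ and $X$ normal.} Consider the sheaves $g_*\Lambda$, where $g\colon X'\to X$ is finite and $X'$ is normal and integral with $p\ne0$. They generate $D^b_c(U,\Lambda)$ as a thick subcategory. To see this, let $\xi$ be a generic point of the support of a constructible sheaf. By Sylow's theorem, its stalk becomes unipotent over an extension $L/\kappa(\xi)$ of degree prime to $p$. Let $X'$ be the normalization in $L$ of the closure of $\xi$. Near $\xi$, the sheaf is a summand of a successive extension of copies of $g_*\Lambda$. Noetherian induction on the support proves the claim.

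So we may assume that $F=\Lambda$ and $X=\Spec B$, where $B$ is normal, $p$-torsion-free and complete along $Z$, and $Z$ is regular.

\emph{Step 2: removal of multiplicities.} The largest perfect subfield $\kappa_0$ of $\kappa(y)$ lies in $\Order_Z$, because $Z$ is normal. By completeness we get a map $W(\kappa_0)\to B$. Let $K_0=W(\kappa_0)[1/p]$.

Let $\eta$ be a generic point of $Y_y$. The largest perfect subfield of $\kappa(\eta)$ lies in the normalization of $\Order_{Y,y}/\eta$. So it embeds over $\kappa_0$ into a finite normal extension $l$ of $\kappa(y)$. The invariants of $\mathrm{Aut}(l/\kappa(y))$ in the largest perfect subfield of $l$ form a perfect field contained in a finite purely inseparable extension of $\kappa(y)$, hence in $\kappa_0$. Thus the largest perfect subfield of $\kappa(\eta)$ is algebraic over $\kappa_0$.

This is the hypothesis of Epp's theorem (\cite{Epp73}, \cite[Tag 09F9]{Sta}) for $W(\kappa_0)\to\Order_{X,\eta}$. The theorem provides a finite extension $K_1/K_0$ such that the normalized base change has ramification index one over the ring of integers $\Order$ of $K_1$. As $\kappa_0$ is perfect, this persists when $K_1$ is enlarged. So we may take one Galois extension $K_1$, with group $G$, for all $\eta$.

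Choose an exact sequence $0\to\Lambda\to I^0\to I^1\to I^2\to N\to0$ with each $I^j$ finite free over $\Lambda[G]$. Its class in $H^3(K_0,N^\vee)$ vanishes, since $\mathrm{cd}_pK_0\le2$. So $\Lambda$ is a summand of $I^\bullet$ in $D^b_c(K_0,\Lambda)$. Pulling back to $U$, we see that $\Lambda$ lies in the thick subcategory generated by $g_*\Lambda$, where $g$ is the normalization of $X$ in $U\otimes_{K_0}K_1$.

Hence we may assume that $B$ is a flat $\Order$-algebra and that $A=B/\pi$ is reduced at the generic points of $Y_y$. Here $\pi$ is a prime element of $\Order$. Let $W\subset\Order$ be the Witt ring of its residue field.

\emph{Step 3: a generically \'etale projection.} Put $s=\delta(y)$ and $c=\dim A_y$. Choose $b_1,\dots,b_s\in A_y$ lifting a $p$-basis of $\kappa(y)$, and a system of parameters $t_1,\dots,t_c$ of $A_y$. We can arrange that the $db_i$ and $dt_j$ span $\Omega^1_{\kappa(\eta)}$ for each minimal prime $\eta$ of $A_y$.

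This is clear if $c=0$. Otherwise, note that $\dim\Omega^1_{\kappa(\eta)}=s+\dim(A_y/\eta)\le s+c$ by \cite{Kun76}. Take $h\in\mathfrak m_y\cdot(t)$ lying in all minimal primes except $\eta$, and not in $\eta$. Adding $h^pa$ to one of our elements changes its differential by $h^p\,da$ at $\eta$, and changes nothing at the other minimal primes. It preserves the ideal $(t)$ and the residue classes of the $b_i$. The forms $da$ span $\Omega^1_{\kappa(\eta)}$, so we can make the required changes one element and one $\eta$ at a time.

Lift these elements to $B_y$ and shrink $X$ around $y$. We may then assume that they lie in $B$, that $b$ is a $p$-basis of $\Order_Z$ consisting of units, that $V(\pi,t)=Z$ as sets, and that every component of $Y$ contains $y$. If $c=0$, we may assume that $A=\Order_Z$. Let $\hat B$ be the completion along $Z$. Let $P$ be the canonical lifting of $\Order_Z$ over $W[b^{\pm1}]$. Formal \'etaleness gives a map $P\to\hat B$, and hence a finite homomorphism
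\[
S=(P\otimes_W\Order)[[t_1,\dots,t_c]]\to\hat B.
\]
If $c=0$, it is an isomorphism and (e) applies.

Let $c\ge1$. The primes of $\hat B/\pi$ over the generic point of $S/\pi$ are minimal, so they lie over minimal primes of $A$. We have $\Omega^1_{\hat B/\pi}=\Omega^1_A\otimes_A\hat B/\pi$ by relative perfectness. Thus $S/\pi\to\hat B/\pi$ is unramified at these primes. Since $\hat B$ is $\pi$-torsion-free, it is finite \'etale over $S[1/\varphi]$ for some $\varphi\in S\setminus\pi S$. Let $g\colon\Spec\hat B\to\Spec S$ be the projection. It remains to show that $g_*\Lambda$ is good along the generic point of $Z=V(\pi,t)$.

\emph{Step 4: algebraization.} We may assume that $t_c$ divides $\varphi$. After a substitution $t_j\mapsto t_j+t_c^{N_j}$ for $j<c$, the image of $\varphi$ in $\Order_Z[[t_c]]$ is nonzero. By passing to a smaller formal neighborhood, we make its lowest coefficient a unit. Put $S'=(P\otimes_W\Order)[[t_1,\dots,t_{c-1}]]$ and $x=t_c$. By Weierstrass preparation, we may take $\varphi$ to be a distinguished polynomial in $S'[x]$. Then $S'[x]/\varphi^j=S/\varphi^j$ for all $j$, and $S$ is the $\varphi$-adic completion of $S'[x]$.

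We have $\dim S'/p=\dim Z+c-1<d$. Also $\dim S'(x)/p<d$, since a prime of $(S'/p)[x]$ of height $\dim(S'/p)+1$ contains a monic polynomial. By induction and (d), every complex is good on $\Proj^1_{S'}$. By (a), every complex pulled back from $\Affine^1_{S'}$ is good on $\Spec S$.

The sheaf $g_*\Lambda$ is an extension of its restriction to $V(\varphi)$ by the extension by zero of a local system on $S[1/p\varphi]$. The former is pulled back from $\Affine^1_{S'}$. For the latter we use Elkik's theorem \cite[Th\'eor\`eme 5]{Elk73}: the henselization and the completion along $\varphi$ have the same finite \'etale covers after inverting $\varphi$. So the latter sheaf is pulled back from a constructible sheaf $F_1$ on $T[1/p]$, for some factorization $\Spec S\to T\xrightarrow{h}\Affine^1_{S'}$ with $h$ affine and \'etale. As $F_1$ is a summand of $h^*h_!F_1$, its pullback is good. Hence $g_*\Lambda$ is good.
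\end{proof}

\section{Mod $p$ case I: finiteness}

We first move the finiteness result of \cite{KS19} for a torus from $Y_{\RPS}$ to $Y_{\RP}$.

\begin{Prop}\label{prop: torus}
Let $\Order$ be a complete discrete valuation ring of characteristic $(0,p)$ with perfect residue field $\kappa$. For $X=\Spec\Order[b_1^{\pm1},\dots,b_s^{\pm1}]$, we have $R\Psi\Lambda\in D_0(Y)$.
\end{Prop}

\begin{proof}
Put $A=\kappa[b^{\pm1}]$. By \cite[Theorem 3.4 (2), Proposition 2.2]{KS19}, there are $G\in D_0(Y)$ and a morphism $G\to R\Psi\Lambda$ that is invertible on $Y_{\RPS}$. By (F), it is invertible on the relative perfection of a polynomial $A$-algebra in any set of variables. These are the free relatively perfect algebras. Any relatively perfect $A$-algebra $R$ has a canonical simplicial resolution $R_\bullet\to R$ by free ones. The realization of $G(R_\bullet)$ is $G(R)$, because this holds for $\Ga$. It suffices to prove the same for $R\Psi\Lambda$.

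Let $A_\infty=\bar\Order[b^{\pm1/p^\infty}]$, where $\bar\Order$ is the integral closure of $\Order$ in an algebraic closure of its fraction field. The Galois group $\Gamma$ of $A_\infty[1/p]$ over $U$ has finite $p$-cohomological dimension. So $R\Gamma(\Gamma,\,\cdot\,)$ commutes with realizations. By Galois descent, it suffices to treat the functor $R\mapsto R\Gamma(\tilde R\otimes A_\infty[1/p],\Lambda)$. The ring $\tilde R\otimes A_\infty$ is $p$-henselian, so we may replace it by its $p$-completion $T$.

Let $A^\flat=\bar\Order^\flat[b^{\pm1/p^\infty}]$, where $\bar\Order^\flat$ is the tilt of the completion of $\bar\Order$, and let $\varpi=p^\flat$. Then $A^\flat$ is a perfect $A$-algebra with $A^\flat/\varpi=A_\infty/p$. We have $\tilde R/p=R\otimes_\kappa\Order/p$ by uniqueness of liftings, so $T/p=R\otimes_AA_\infty/p$. This is flat and relatively perfect over $A_\infty/p$. Hence $T$ is perfectoid, and $T^\flat$ is the $\varpi$-completion of $R\otimes_AA^\flat$. By \cite[Theorem 2.2.7]{CS24}, there is a functorial isomorphism
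\[
R\Gamma(T[1/p],\Lambda)\cong R\Gamma(T^\flat[1/\varpi],\Lambda).
\]
Frobenius minus one is bijective on $\varpi T^\flat$. By Artin--Schreier theory, the right side is thus the fiber of Frobenius minus one on $R\otimes_A(A^\flat[1/\varpi]/\varpi A^\flat)$. This functor commutes with our realization, since $R$ and the $R_m$ are flat over $A$.
\end{proof}

\begin{Prop}\label{prop: finiteness}
Theorem \ref{thm: main} (1) holds.
\end{Prop}

\begin{proof}
By d\'evissage we may take $n=1$. By Corollary \ref{cor: local} (1), we may assume that $X$ is affine and $p$-complete, so that $(*)$ holds. Call $F$ good if $R\Psi F\in D_0(Y)$. We check the conditions of Proposition \ref{prop: devissage}, using Proposition \ref{prop: Psi} throughout.

Conditions (a) and (b) follow from Corollary \ref{cor: local}, and (c) from Proposition \ref{prop: quasifinite}. Condition (e) follows from Proposition \ref{prop: torus} by restriction. For (d), Proposition \ref{prop: approximation} gives a morphism $N\to R\Psi F$ with $N\in D_0(\Proj^1_Y)$ whose cone $M$ vanishes on $\Spec B(x)/p$. This subset contains the generic points of all fibers of $\Proj^1_Y\to Y$. Moreover $Rf_*M\in D_0(Y)$. Hence $M\in D_0(\Proj^1_Y)$ by Proposition \ref{prop: quasifinite}.
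\end{proof}

\section{Trace morphisms}\label{sec: trace}

Let $X$ be smooth over $\Order_K$, with $r$ as in the introduction. By Proposition \ref{prop: finiteness} and full faithfulness, the trace of \cite[Theorem 3.4]{KS19} extends uniquely to a morphism
\[
\tau\colon R\Psi\Lambda_n(r+1)[r+1]\to\nu_n(r)
\]
on $Y_{\RP}$, and the duality for Tate twists holds there. For a prime element $\pi$ and units $u_i\in\tilde R$, we have
\begin{equation}\label{eq: symbol}
\tau\{u_1,\dots,u_r,\pi^au_0\}=a\,\dlog\bar u_1\wedge\dots\wedge\dlog\bar u_r.
\end{equation}
On $Y_{\RPS}$ this is the definition \cite[Proposition 5.1]{KS19}. The general case follows, because $R$ is a quotient of a free relatively perfect algebra and the symbol depends on the $u_i$ only modulo a power of $p$.

Let $P$ be standard of rank $r$. A lifted $p$-basis $x$ defines a morphism $\tau_x$ for $\Spec P$, by restriction from $\Affine^r_{\Z_p}$. It satisfies \eqref{eq: symbol} and the duality for Tate twists. By that duality, any morphism with the same source and target is a locally constant multiple of $\tau_x$. Evaluate on $\{x_1,\dots,x_r,p\}$ over the dense open set where the $x_i$ are units. Its image has order $p^n$, so $\tau_x$ does not depend on $x$. We denote it by $\tau_P$ and regard it, after a shift, as a morphism $R\Psi\K_U\to\K_Y[1]$.

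Given a closed immersion $e\colon X'\to X$ and a morphism $\sigma\colon R\Psi\K_U\to\K_Y[1]$, let $e^!\sigma\colon R\Psi\K_{U'}\to e^!\K_Y[1]$ be adjoint to
\[
e_*R\Psi\K_{U'}=R\Psi e_*Re^!\K_U\to R\Psi\K_U\xrightarrow{\sigma}\K_Y[1].
\]

\begin{Prop}\label{prop: sign}
Let $e\colon\Affine^r_{\Z_p}\to\Affine^{r+1}_{\Z_p}$ be the hyperplane $t=0$. Under $\gamma_e$, we have $e^!\tau=\pm\tau$.
\end{Prop}

\begin{proof}
By duality on $\Affine^r_{\Z_p}$, we have $e^!\tau=c\tau$ for some $c\in\Lambda_n$. Invert the coordinates $x_1,\dots,x_r$. Up to sign, the Gysin image of $\{x_1,\dots,x_r,p\}$ is the boundary of the class $\{t,x_1,\dots,x_r,p\}$ defined on $t\ne0$. Boundary maps commute with passage to nearby cycles and with $\tau$. By \eqref{eq: symbol}, the image under $\tau$ is therefore the boundary of $\pm\dlog t\wedge\dlog x_1\wedge\dots\wedge\dlog x_r$. This is $\pm\gamma_e(\dlog x_1\wedge\dots\wedge\dlog x_r)$, so $c=\pm1$.
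\end{proof}

Define signs $\varepsilon_r$ by $\varepsilon_0=1$ and $e^!(\varepsilon_{r+1}\tau)=\varepsilon_r\tau$. For $P$ standard of rank $r$, put $\Tr_P=\varepsilon_r\tau_P$. Now let $X=\Spec B$ satisfy $(*)$. Passing to the $p$-completion $\hat B$ changes neither $R\Psi\K_U$ nor $\K_Y$. Choose a chart $e\colon P\to\hat B$ and put $\Tr_X=e^!\Tr_P$.

\begin{Prop}\label{prop: affine trace}
For affine $X$, the morphism $\Tr_X$ does not depend on the chart. We have $e_*\theta_F=\theta_{e_*F}$, where $F$ also denotes its pullback to $\hat B[1/p]$. Both $\Tr_X$ and $\theta_F$ commute with localization and with completion along closed subsets of $Y$.
\end{Prop}

\begin{proof}
A localization or completion of $B$ has as a chart the corresponding $p$-completed localization or completion $P'$ of $P$. The map $P\to P'$ is regular and preserves lifted $p$-bases. This gives the last assertion for these charts. It also shows that completing a chart does not change $\Tr_X$. Replacing $P$ by $P[[z]]$ does not change it either, by Proposition \ref{prop: sign} and base change. Independence now follows from Proposition \ref{prop: charts}. The formula for $e_*\theta_F$ follows from the adjunctions for $e$ on the two fibers.
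\end{proof}

\section{Mod $p$ case II: duality}

In this section $n=1$. Wherever the trace has been defined, let $C(F)$ be the cone of $\theta_F$. It lies in $D_0(Y)$ by Propositions \ref{prop: finiteness} and \ref{prop: KY}.

Let $P$ be standard of rank $r$. The morphism $\varepsilon_{r+m}\tau$ for $\Proj^m\times\Affine^r$ over $\Z_p$ restricts to a trace on $\Proj^m_P$. On the coordinate affine opens, it is the trace of Section \ref{sec: trace}.

\begin{Prop}\label{prop: projective}
For $f\colon X'=\Proj^m_P\to X=\Spec P$ and $F\in D^b_c(U',\Lambda)$, we have $Rf_*C(F)\cong C(Rf_*F)$.
\end{Prop}

\begin{proof}
We may assume that $P$ is a domain. On the special fiber, the \v Cech class of the product of the $\dlog$ of the affine coordinates gives an isomorphism $Rf_*\Omega^{r+m}[m]\cong\Omega^r$. It commutes with the Cartier operator, so it induces $\rho\colon Rf_*\K_{Y'}\isomto\K_Y$. The resulting morphism
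\begin{equation}\label{eq: relative}
Rf_*D_{Y'}M\to D_YRf_*M
\end{equation}
is invertible for $M\in D_0(Y')$. Indeed, for $M$ locally free, \eqref{eq: Kato} identifies it up to sign with Serre duality. On the generic fiber, the trace $\mathrm{tr}\colon Rf_*\K_{U'}\to\K_U$ gives $Rf_*D_{U'}F\cong D_URf_*F$.

Under these identifications, both $Rf_*\theta_F$ and $\theta_{Rf_*F}$ come from the cup product
\[
R\Psi Rf_*D_{U'}F\otimes^LR\Psi Rf_*F\to R\Psi Rf_*\K_{U'}.
\]
It is followed by $\alpha=\rho\circ Rf_*\Tr_{X'}$ in the first case and by $\beta=\Tr_X\circ R\Psi(\mathrm{tr})$ in the second. The complex $Rf_*\K_{U'}$ is a sum of shifted Tate twists. So the duality for Tate twists gives
\[
\Hom(R\Psi Rf_*\K_{U'},\K_Y[1])=H^0(U,D_URf_*\K_{U'})=H^0(U',\Lambda)=\F_p.
\]
We have $\alpha\ne0$, since it corresponds to $\Tr_{X'}\ne0$ under \eqref{eq: relative}. We have $\beta\ne0$, since $\mathrm{tr}$ has a section. So $\alpha$ and $\beta$ differ by a unit, and the cones agree.
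\end{proof}

\begin{Prop}\label{prop: mod p}
For affine $X$ satisfying $(*)$ and $n=1$, the morphism $\theta_F$ is invertible.
\end{Prop}

\begin{proof}
Call $F$ good if $C(F)=0$ on every affine open. We again check the conditions of Proposition \ref{prop: devissage}. Condition (a) follows from Proposition \ref{prop: affine trace}, and (b) from Corollary \ref{cor: local} (3).

For (c), let $g\colon X'\to X$ be finite. We may assume that $X$ is affine and $p$-complete, with a chart $P$. Embed $X'$ in $\Affine^m_P$; it is then closed in $\Proj^m_P$. Propositions \ref{prop: affine trace} and \ref{prop: projective} give $g_*C(F)\cong C(g_*F)$. Now apply Proposition \ref{prop: quasifinite}.

For (d), choose a chart $P$ of $B$ and push $F$ forward to $\Proj^1_P$. The support of $C(F)$ contains no generic point of a fiber, and $Rf_*C(F)=0$ by Proposition \ref{prop: projective}. So $C(F)=0$ by Proposition \ref{prop: quasifinite}.

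For (e), let $g\colon\Spec\Order[b^{\pm1}]\to\Spec W[b^{\pm1}]$ be the projection, with $b=(b_1,\dots,b_s)$. By (c), it suffices to show that the pullback of the local system $g_*\Lambda$ is good on $\Spec P$. The traces for $P$ and for $W[b^{\pm1}]$ are both restricted from $\Z_p[b]$. So it suffices to treat $g_*\Lambda$ itself.

The two tori have the same reduced special fiber. The morphism $\theta_{g_*\Lambda}$ is the duality morphism for $\Lambda$ on $\Order[b^{\pm1}]$, formed with $\sigma=\Tr\circ\mathrm{cores}$. By the duality for Tate twists over $\Order$, we have $\sigma=c\tau$ for some $c\in\F_p$. For a prime element $\pi$ of $\Order$, the norm $N\pi$ is a prime element of $W$. Hence
\[
\sigma\{b_1,\dots,b_s,\pi\}=\Tr\{b_1,\dots,b_s,N\pi\}\ne0
\]
by \eqref{eq: symbol}. So $c\ne0$, and $\theta_{g_*\Lambda}$ is invertible.
\end{proof}

\section{General case}

\begin{Prop}
Theorem \ref{thm: main} (2) and (3) hold.
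\end{Prop}

\begin{proof}
First let $X$ be affine and $n$ arbitrary. By Proposition \ref{prop: affine trace}, we may assume that $X=\Spec P$ with $P$ standard of rank $r$. By d\'evissage, we may assume that $F$ is a sheaf killed by $p$. The inclusion $\Lambda\to\Lambda_n$ gives
\[
R\sheafhom_\Lambda(F,\Lambda(r+1))\isomto R\sheafhom_{\Lambda_n}(F,\Lambda_n(r+1)).
\]
The morphisms $\tau$ commute with the inclusions $\Lambda\to\Lambda_n$ and $\nu_1(r)\to\nu_n(r)$ \cite[Proposition 5.2]{KS19}. Together with \eqref{eq: change n}, this identifies $\theta_F$, up to sign, with the corresponding morphism for $n=1$. It is invertible by Proposition \ref{prop: mod p}.

Now let $X$ be any scheme satisfying $(*)$. On each affine open, the case $F=\K_U$ gives
\[
R\sheafhom(R\Psi\K_U,\K_Y[1])\cong R\Psi\Lambda_n.
\]
This complex has no cohomology in negative degrees. So the morphisms $R\Psi\K_U\to\K_Y[1]$ form a Zariski sheaf. The traces on two affine opens agree on their common principal opens by Proposition \ref{prop: affine trace}. Hence they glue uniquely to a morphism $\Tr_X$. The morphism $\theta_F$ is invertible because it is so locally.
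\end{proof}

This completes the proof of Theorem \ref{thm: main}, and with it that of Theorem \ref{thm: intro}.

\end{document}
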